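# The birth-to-death ratio does not decide the multitype contact process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Neuhauser conjectured in 1992 that when two contact processes compete for space, the one with the larger ratio of birth rate to death rate wins. We disprove this in every dimension and for every symmetric, irreducible, finite-range dispersal kernel. Except in the one-dimensional nearest-neighbour model, a sufficiently slow type beats a fast type whose ratio is larger by a fixed factor. In that model the advantage goes to the fast type, and we compute the first correction to the conjectured phase boundary. We also prove that, for fixed death rates, the conjecture holds asymptotically as the birth rates grow.

## 1. Introduction

Let $K$ be a symmetric probability distribution on $\mathbb Z^d\setminus\{0\}$ whose support is finite and generates $\mathbb Z^d$. In the multitype contact process $\xi_t\in\{0,1,2\}^{\mathbb Z^d}$, a site $x$ makes the transitions
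$$
i\to0\ \text{ at rate }\delta_i,\qquad 0\to i\ \text{ at rate }\ \beta_i\sum_yK(x-y)\mathbf 1\{\xi(y)=i\}\qquad(i=1,2).
$$
Put $\lambda_i=\beta_i/\delta_i$ and $R=\delta_1/\delta_2$. Let $\lambda_c$ be the critical value of the one-type process.

Neuhauser [12] conjectured that the type with the larger $\lambda_i$, if supercritical, drives out the other. This is Problem 1 in Durrett's Wald lecture [5].

### Previous results

- For $\delta_1=\delta_2$, Neuhauser [12] proved the conjecture. Mountford, Barrios Pantoja and Valesin [11] added linear takeover and complete convergence. Alvarenga and Valesin [2] proved tightness and a central limit theorem for the one-dimensional interface.
- Monotonicity extends Neuhauser's theorem to a type with both the larger birth rate and the smaller death rate; see [14].
- For unequal death rates, Stover [14] proved survival of type 2, though not exclusion of type 1, under a condition that forces $\lambda_2>\lambda_c(1+\lambda_1)$.
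- For $\lambda_1=\lambda_2$, de Oliveira and Dickman [13] found numerically that the slow type has an advantage in small systems. They reported that it vanishes for large systems or large birth rates.

### New results

Say that **type $i$ wins** if there is $v>0$ such that, from every initial configuration with infinitely many $i$'s:

- almost surely, for all large $t$, the other type is absent from $\{\|x\|\le vt\}$;
- $\liminf_{t\to\infty}P(\xi_t(0)=i)>0$.

In particular, from any translation-invariant law under which both types are almost surely present, the loser's density tends to $0$ and the winner's does not.

**Theorem 1.** *Suppose $K$ is not the nearest-neighbour kernel on $\mathbb Z$. There are $c_K>0$ and $\lambda_K<\infty$ such that type 2 wins whenever*
$$
\lambda_2\ge\lambda_K,\qquad R\ge\lambda_2,\qquad \lambda_1\le(1+c_K)\lambda_2 .
$$

**Theorem 2.** *Let $d=1$ and $K(\pm1)=\frac12$. Put*
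$$
F(x)=\frac{13x-8x^2}{12},\qquad \kappa(R)=F\Big(\frac R{R+3}\Big)-F\Big(\frac1{3R+1}\Big).
$$
*Fix $R>0$ and $h\in\mathbb R$, and let $\lambda_2=\lambda_1(1+h\lambda_1^{-4})$. For all sufficiently large $\lambda_1$, type 1 wins if $h<\kappa(R)$, and type 2 wins if $h>\kappa(R)$.*

The two arguments of $F$ have sum less than $1$, and their difference has the sign of $R-1$. Hence $\kappa(R)$ has the sign of $R-1$. In this model the conjecture therefore fails for *every* pair of unequal death rates. For example, $\kappa(3)=41/150$.

**Corollary.** *For every $d$ and $K$, there are rates for which the type with the strictly smaller ratio $\beta_i/\delta_i$ wins.*

The conjecture does survive in an asymptotic form.

**Theorem 3.** *For every $K$, $R>0$ and $\theta>1$, there is $\lambda_0$ such that type 2 wins whenever $\lambda_2\ge\max(\lambda_0,\theta\lambda_1)$.*

All three theorems concern large birth rates. We do not determine the phase diagram near $\lambda_c$.

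### Method

Our argument has parallels with Durrett and Yao's study of the symbiotic contact process [7]. There, single particles are short-lived and pairs are long-lived. They locate the transition by separating the two time scales, building a supermartingale that counts pairs and gives a small weight to their precursors, and applying a block construction.

Our model contains a hidden symbiosis. A lone fast particle surrounded by slow ones dies quickly, but two adjacent fast particles refill each other's sites and live of order $\lambda_1$ times longer. If pairs never died, the number of adjacent fast pairs would be a martingale for the reduced dynamics exactly when $\lambda_1=\lambda_2$. The rare death of an isolated pair breaks the tie, which gives Theorem 1.

For Theorem 2 we compute an edge speed from the law of the gaps at the edge, which resembles the one-dimensional argument of [7].

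## 2. A block lemma

Write $\|\cdot\|$ for the sup norm, $Q_n=\{x:\|x\|\le n\}$, and $\rho=\max\{\|x\|:K(x)>0\}$. Sites $x,y$ are *neighbours* if $K(x-y)>0$. Components of sets of sites, and the distance $|x-y|$, refer to this graph.

Construct the process from independent Poisson families of death marks and birth arrows for each type. With the order $2<0<1$, every mark and arrow preserves the order of configurations. Adding type-1 arrows can only increase the configuration.

**Lemma 2.1.** *Suppose $\xi_0$ has infinitely many $i$'s. Fix $T>0$ and integers $L,n\ge1$. Let $E_z$ be the translate by $Lz$ of a positive-probability event determined by the marks and arrows after time $T$. Almost surely there is $z$ such that $\xi_T\equiv i$ on $Lz+Q_n$ and $E_z$ occurs.*

*Proof.* A prescribed local pattern of marks and arrows lets a given $i$ fill a nearby cube by time $T$, whatever the rest of the configuration. The pattern has probability bounded below, and distant patterns are independent. So infinitely many cubes are filled.

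The family $(E_z)$ is independent of $\xi_T$ and is mixing. By Chebyshev's inequality along a sparse subsequence, any given infinite set almost surely contains a $z$ for which $E_z$ occurs. ∎

Given integers $1\le a<b$ and $L\ge\rho$, the *frozen process* $\bar\xi$ starts with 2's on $Q_{aL}$ and 1's elsewhere. All its sites outside $\Lambda=Q_{bL}$ are held in state 1.

**Lemma 2.2.** *There is $\varepsilon_0=\varepsilon_0(d,b)>0$ such that type 2 wins if, for some $L\ge\rho$ and $T>0$,*
$$
P\big(\bar\xi_t\text{ has no 1 in }Q_L\text{ for all }t\le T,\ \ \bar\xi_T\equiv2\text{ on }Q_{(a+1)L}\big)\ge1-\varepsilon_0.\tag{2.1}
$$

Results of this kind are known [3, Chapter 7]. We give a short proof, whose first step uses an idea from Lipschitz percolation [4].

*Proof.* A *block* is a pair $(z,n)$ with $z\in\mathbb Z^d$ and $n\ge1$. Blocks at sup distance one are adjacent. A block is *open* if the event in (2.1), translated by $(Lz,nT)$, occurs, and *closed* otherwise. It is *wet* if $\xi_{nT}\equiv2$ on $Lz+Q_{aL}$.

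Suppose $(z,n)$ is wet and open. By monotonicity, $(z',n+1)$ is wet whenever $\|z'-z\|\le1$, and there is no 1 in $(Lz+Q_L)\times[nT,(n+1)T]$.

Openness has dependence range at most $2b$. Counting connected sets shows that, for small $\varepsilon_0$, every block $u$ and every $m\ge1$,
$$
P\big(u\text{ lies in a finite connected set of size}\ge m\text{ with closed fraction}\ge\tfrac1{15}\big)\le2^{-m}.\tag{2.2}
$$
A *witness* for $u$ is a finite connected set containing $u$ with closed fraction at least $\frac13$. Call $u$ *safe* if it has no witness. Safe blocks are open, and $P(u\text{ safe})\ge\frac12$.

**Step 1.** *If $o=(z_0,1)$ is wet and safe, $u=(z,n)$ is safe, and $m:=\|z-z_0\|\le(n-1)/2$, then $u$ is wet.*

Choose a doubly infinite self-avoiding path with steps of sup norm one that is at $z_0$ at index $0$ and at $z$ at index $m$. Using its index as the space coordinate, we may write $o=(0,1)$ and $u=(m,n)$.

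Start with the 1-Lipschitz function $f(i)=\max(1-i,\,m-n+i)$ on $\{1,\dots,n\}$, whose graph joins $o$ to $u$. While the endpoints have not moved and the graph contains a closed block $(j,i)$, replace $f$ by $\max(f,\ j+1-|\cdot-i|)$. This procedure terminates. If the endpoints never move, the final graph is open and $u$ is wet.

Otherwise, trace back the replacements that caused an endpoint to move. We obtain distinct closed blocks $(j_l,i_l)$, $1\le l\le k$, and blocks $(j_0,i_0),(j_{k+1},i_{k+1})\in\{o,u\}$ with
$$
j_1=j_0-|i_1-i_0|,\qquad j_{l+1}=j_l+1-|i_{l+1}-i_l|\ \ (1\le l<k),\qquad j_{k+1}\le j_k-|i_{k+1}-i_k|.
$$
Let $V=\sum_{l=0}^k|i_{l+1}-i_l|$. Summing gives $V\le k-1+j_0-j_{k+1}\le k-1+V/2$, so $V\le2k-2$. Joining the blocks with indices $0,\dots,k$ by shortest paths uses at most $1+V+k\le3k$ blocks. This is a witness for $o$ or $u$, a contradiction.

**Step 2.** *If a path of unsafe blocks joins $u$ to a block at distance $m$, the event in (2.2) occurs.*

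Choose a witness, of size $n_v$, for each $v$ on the path. Go through the witnesses in decreasing order of size, keeping each one that is disjoint from those already kept. Every $v$ is then within distance $2n_{v^*}-2$ of some $v^*$ whose witness was kept.

Erase loops from the sequence of the $v^*$ to get distinct $v_1,\dots,v_j$, and put $N=\sum_i n_{v_i}$. Joining $u,v_1,\dots,v_j$ and the far end of the path uses at most $4N$ blocks. Adding the $j$ disjoint witnesses gives a connected set of between $m$ and $5N$ blocks, at least $N/3$ of them closed.

**Step 3.** By Lemma 2.1, almost surely some $(z_0,1)$ is wet and safe. Assign to $(x,t)$ the block $(\lfloor x/L\rfloor,\lfloor t/T\rfloor)$.

Suppose a 1 is present in block $(z,n)$, with $n$ large and $\|z\|\le n/8$. Follow its ancestral line backwards until the block has moved by $\lfloor n/8\rfloor$. None of the blocks visited is both wet and open, so by Step 1 all are unsafe. By Step 2 and Borel–Cantelli, this happens for only finitely many $(z,n)$.

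Finally, Step 1 gives $\liminf_nP((0,n)\text{ wet})\ge\frac12$. Hence $\liminf_tP(\xi_t(0)=2)\ge\frac12e^{-\delta_2T}$. ∎

## 3. Lyapunov functions and the proof of Theorem 3

We use exponential weights, as in [8]. For $0<\alpha\le1$ and $A\subset\mathbb Z^d$, put
$$
w(x)=e^{-\alpha|x|},\quad K_A(x)=\sum_{y\in A}K(x-y),\quad W(A)=\sum_{x\in A}w(x),\quad I(A)=\sum_{x\in A}w(x)(1-K_A(x)).
$$
Let $\partial A=\{x\in A:K_A(x)<1\}$. We claim that
$$
W(A)\le C_\alpha I(A)\qquad\text{if }0\notin A.\tag{3.1}
$$
Indeed, a geodesic from $x\in A$ to $0$ passes through some $y\in\partial A$, and then $w(x)=w(y)w(x-y)$. So $W(A)\le W(\partial A)W(\mathbb Z^d)\le C_\alpha I(A)$.

Consider a generator $\mathcal L$ on sets in which each move is attached to a site, with bounded total rate per site. Call $Z$ a *Lyapunov function* if a move at $x$ changes $Z$ by at most $Cw(x)$, and
$$
cW\le Z\le CW,\qquad \mathcal LZ\le-cI,
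$$
for some $c,C>0$. Let $\mathcal L_\Lambda$ contain only the moves at sites of $\Lambda$.

Put $w_n=\min_{Q_n}w$. Since $|\cdot|$ and $\|\cdot\|$ are comparable, we can choose $a$ and then $b>a+1$ so that, as $L\to\infty$,
$$
W(Q_{aL}^c)+T_0W(\Lambda^c)=o(w_L),\qquad\text{where }T_0=1/w_{(a+1)L},\quad\Lambda=Q_{bL}.
$$

**Lemma 3.1.** *Let $Z$ be a Lyapunov function. Let $A_t\supset\Lambda^c$ be a jump process, not necessarily Markov, with $A_0=Q_{aL}^c$. Let $\tau$ be the minimum of $T_0$ and the first time $A_t$ meets $Q_L$. Suppose*
$$
EZ(A_\tau)-Z(A_0)\le E\int_0^\tau\mathcal L_\Lambda Z(A_t)\,dt+W(A_0).\tag{3.2}
$$
*Then, as $L\to\infty$, uniformly over such processes,*
$$
P(\tau<T_0)+\frac1{T_0}\int_0^{T_0}P\big(t<\tau,\ A_t\cap Q_{(a+1)L}\ne\emptyset\big)\,dt\to0.
$$

*Proof.* Before $\tau$, (3.1) gives $\mathcal L_\Lambda Z(A_t)\le-c'W(A_t)+C'W(\Lambda^c)$. So (3.2) yields
$$
EW(A_\tau)+E\int_0^\tau W(A_t)\,dt=o(w_L).
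$$
If $\tau<T_0$, then $W(A_\tau)\ge w_L$. If $A_t$ meets $Q_{(a+1)L}$, then $W(A_t)\ge1/T_0$. Apply Markov's inequality. ∎

**Proof of Theorem 3.** By scaling and monotonicity, take $\delta_2=1$ and $\lambda_2=\theta\lambda_1$. Put $S(x)=RK_A(x)+\theta(1-K_A(x))$. Let $\mathcal L$ add $x\notin A$ at rate $RK_A(x)/S(x)$ and remove $x\in A$ at rate $R\theta(1-K_A(x))/S(x)$.

Summing over unordered pairs, define
$$
Z(A)=\sum_{\{x,y\}}K(x-y)(w(x)+w(y))\,\psi(|A\cap\{x,y\}|),
$$
where $\psi(0)=0$, $\psi(1)=\theta$ and $\psi(2)=\theta+R$. Adding $x$ increases $Z$ by an amount between $(1+e^{-\alpha})w(x)S(x)$ and $(1+e^\alpha)w(x)S(x)$. Since $\sum_{x\notin A}w(x)K_A(x)\le e^\alpha I(A)$,
$$
\mathcal LZ\le R(1+e^{-\alpha})(e^{2\alpha}-\theta)I .
$$
So $Z$ is a Lyapunov function for small $\alpha$.

The chain generated by $\mathcal L_\Lambda$ satisfies (3.2) by Dynkin's formula. By Lemma 3.1 we can fix $L$ and $T$ so that, with probability at least $1-\varepsilon_0/2$, it avoids $Q_L$ up to time $T$ and avoids $Q_{(a+1)L}$ at time $T$.

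Now let $\lambda_1\to\infty$. With probability tending to one, each vacancy of $\bar\xi$ in a fixed time interval is filled before the next death. The total time with a vacancy tends to zero in probability. A lone vacancy at $x$ is filled by a 1 with probability $RK_A(x)/S(x)$, where $A$ is the set of 1's.

Thus, with the periods containing a vacancy cut out, the set of 1's can be coupled to equal the chain with probability tending to one. The chain almost surely does not jump at $T$. Hence (2.1) holds for large $\lambda_1$. ∎

## 4. Proof of Theorem 1

Take $\delta_2=1$, $\delta_1=R$, $\lambda_1=\lambda$ and $\lambda_2=\theta\lambda$. By monotonicity, it suffices to find $\theta\in[\frac12,1)$ such that type 2 wins for all large $\lambda$ and all $R\ge\theta\lambda$.

### 4.1 The reduced dynamics

Call $A\subset\mathbb Z^d$ *admissible* if it has no isolated sites. A *dimer* is a component of $A$ with exactly two sites. Let $\mathcal L$ act on admissible sets by the following moves at $x$.

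1. If $x\notin A$ and $K_A(x)>0$, add $x$ at rate $1$.
2. If $x\in\partial A$, delete $x$ and all sites thereby isolated, at rate $\theta(1-K_A(x))/K_A(x)$.
3. If $x$ lies in a dimer, delete the dimer at rate $\frac12$.

Moves 1 and 2 are called *flips*. All nonzero rates are bounded above and below by positive constants depending only on $K$.

**Lemma 4.1.** *There is $M=M(K)$ with the following property. If $A$ is admissible and $x\in\partial A$, then at most $M$ flips within distance $M$ of $x$ can produce a dimer within distance $M$ of $x$.*

*Proof.* Choose neighbours $x'\in A$ and $y\notin A$ of $x$.

Suppose first that $\mathbb Z^d\setminus\{x,x'\}$ is connected. Join $y$ to every outside neighbour of $\{x,x'\}$ by paths avoiding $x$ and $x'$. Walk along these paths, deleting each site that is still in $A$. Each deletion is allowed, because the preceding site is outside $A$. The sites $x,x'$ are never isolated, and they end as a dimer. Up to translation there are finitely many triples $(x,x',y)$, so the number and range of the flips are bounded.

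It remains to examine connectivity. The graph has degree at least four. Every nonempty finite set therefore has at least four outside neighbours: consider its two extreme points in a generic direction. So removing two sites creates no finite component.

If $d\ge2$, the graph has one end, and connectivity follows. If $d=1$, a residue class modulo $\rho$ that avoids $x$ and $x'$ joins the two ends. Such a class exists unless $K$ has support $\{\pm1,\pm2\}$ and $x'=x\pm1$.

In that last case we may take $x=0$, $x'=1$ and $y\in\{-2,-1,2\}$. At most two flips reduce it to a case already treated:

- If $y<0$, delete whichever of $-2,-1$ is in $A$, then add $-1$. Use $(x,x',y)=(-1,1,-2)$.
- If $y=2$, delete $3$ if necessary, then add $2$. Use $(x,x',y)=(2,0,3)$. ∎

The next lemma spreads the loss caused by dimers over the whole boundary, in the spirit of essential enhancements [1].

**Lemma 4.2.** *For $\alpha$ and $1-\theta$ sufficiently small, depending only on $K$, the generator $\mathcal L$ has a Lyapunov function $Z$ that does not increase when a component is deleted.*

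*Proof.* Constants here depend only on $K$. Define the weighted pair count
$$
H(A)=\sum_{\{x,y\}\subset A}K(x-y)(w(x)+w(y))=\sum_{x\in A}w(x)K_A(x).
$$
Admissibility gives $cW\le H\le W$. Let $D(A)$ be the total weight of the sites in dimers.

Move 1 contributes at most $(1+e^\alpha)I$ to $\mathcal LH$. Move 2 at $x$ lowers $H$ by at least $(1+e^{-\alpha})w(x)K_A(x)$. Therefore
$$
\mathcal LH\le\big[1+e^\alpha-\theta(1+e^{-\alpha})\big]I-cD.\tag{4.1}
$$

Let $n_z(A)$ be the least number of flips within distance $M$ of $z$ that produce a dimer within distance $M$ of $z$. For $0<\eta<1$, put $g_z=\eta^{n_z}\mathbf 1\{n_z\le M\}$. This depends only on the sites within distance $M+2$ of $z$, and vanishes if none of them is in $A$. The moves that can change $g_z$ have total rate at most $C$.

If $1\le n_z\le M$, some flip of rate at least $c$ multiplies $g_z$ by $1/\eta$. Fixing $\eta$ small enough, we get in all cases
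$$
\mathcal Lg_z\ge g_z-C\,\mathbf 1\{n_z=0\}.
$$
Lemma 4.1 gives $g_z\ge\eta^M$ for $z\in\partial A$. So $G=\sum_zw(z)g_z$ satisfies
$$
0\le G\le CW,\qquad \mathcal LG\ge cI-CD.\tag{4.2}
$$

Put $Z=H-\sigma G$. Choose $\sigma>0$ so small that $Z\ge cW$ and the coefficient of $D$ in the bound for $\mathcal LZ$ is negative. Deleting a component $B$ lowers $H$ by at least $cW(B)$ and changes $G$ by at most $CW(B)$. So for small $\sigma$ it does not increase $Z$.

Finally choose $\alpha$ and $1-\theta$ so small that (4.1) and (4.2) give $\mathcal LZ\le-c'I$. A move at $x$ changes $H$ and $G$ by at most $Cw(x)$. ∎

Fix such $\alpha$, $\theta<1$ and $Z$.

### 4.2 Comparison with the particle system

Fix $L$ and consider the frozen process. Call a component of $\{x:\bar\xi(x)\ne2\}$ *live* if it contains a 1. Let $A(\bar\xi)$ be the union of the live components with at least two sites.

The set $A_t=A(\bar\xi_t)$ is admissible. Every site outside a cube lies on an infinite path outside that cube, so $A_t\supset\Lambda^c$ and $A_0=Q_{aL}^c$. Define $\tau$ as in Lemma 3.1.

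**Lemma 4.3.** *For fixed $L$, uniformly in $R\ge\theta\lambda$,*
$$
EZ(A_\tau)-Z(A_0)\le E\int_0^\tau\mathcal L_\Lambda Z(A_t)\,dt+O(1/\lambda).
$$

*Proof.* Constants may depend on $L$, but not on $\lambda$ or $R$. Write $m(S)$ for the expected time spent in a set $S$ of configurations before $\tau$.

**Slow transitions.** Let $Y$ record the set of 2's and the union of all live components. It determines $A$.

The expected number of jumps of $Y$ before $T_0$ is $O(1)$. Indeed, 2's die at total rate at most $|\Lambda|$, and their births exceed their deaths by at most $|\Lambda|$. Between two such events, at most $|\Lambda|$ components can lose their last 1.

Call a value of $Y$ *tidy* if every site outside $A$ holds a 2. In an untidy state there is either a 1 surrounded by 2's or a vacant component adjacent to a 2. In both cases $Y$ jumps at rate at least $c\lambda$. Hence $m(\text{untidy})=O(1/\lambda)$.

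**Fast transitions.** Let $V$ be the number of vacancies in $A$. The transitions that preserve $Y$ are type-1 births, which lower $V$ by one, and type-1 deaths that leave their component live, which raise $V$ by one.

The numbers of entries into and exits from any set differ by at most one. So the expected numbers of entries and exits by $Y$-preserving transitions differ by $O(1)$. Applied to $\{Y=y,V\ge j\}$ with $j\ge1$, this gives
$$
cR\lambda\,m(Y=y,V=j)\le CR\,m(Y=y,V=j-1)+C .
$$
Since $R\ge\lambda/2$,
$$
m(V\ge1)=O(\lambda^{-1}),\qquad m(V\ge2)+m(\text{untidy},V\ge1)=O(\lambda^{-2}).\tag{4.3}
$$

Let $[A]$ be the configuration with 1's on $A$ and 2's elsewhere. For $x\in A\cap\Lambda$, let $[A,x]$ be $[A]$ with $x$ made vacant. These are exactly the tidy states with $V=0$ and $V=1$. The same balance, applied to the single state $[A,x]$, gives with (4.3)
$$
R\lambda K_A(x)\,m[A,x]=R\,m[A]+O(R/\lambda)+O(1).
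$$
Thus
$$
\lambda K_A(x)\,m[A,x]=m[A]+O(1/\lambda).\tag{4.4}
$$

**Changes of $Z$.** We now apply Dynkin's formula to $Z(A(\bar\xi_t))$.

- *Type-2 deaths.* From $[A]$ these produce exactly move 1. Other states contribute $O(1/\lambda)$.
- *Type-2 births.* These change $A$ only when they occur in $A$. From $[A,x]$, such a birth has rate $\theta\lambda(1-K_A(x))$ and produces move 2. By (4.4), its expected count is $m[A]$ times the rate of move 2, up to $O(1/\lambda)$. By (4.3), other states contribute $O(1/\lambda)$.
- *Type-1 births.* These never change $A$.
- *Type-1 deaths.* These can change $A$ only by deleting a component, which does not increase $Z$. For an upper bound we keep only the death of the partner of $x$ in state $[A,x]$, when $x$ lies in a dimer. Its expected count is
$$
R\,m[A,x]\ge\theta\lambda\,m[A,x]\ge\tfrac12m[A]-O(1/\lambda).
$$
This accounts for move 3.

The sum of these contributions is at most $\sum_Am[A]\,\mathcal L_\Lambda Z(A)+O(1/\lambda)$. The expected time spent outside the states $[A]$ is $O(1/\lambda)$, so the lemma follows. ∎

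**Proof of Theorem 1.** Fix $L$ so large that the quantity in Lemma 3.1 is below $\varepsilon_0/2$. For large $\lambda$, Lemma 4.3 gives (3.2). Also, the expected untidy time before $\tau$ is $O(1/\lambda)$.

Averaging over time, we find $T\in(0,T_0)$ such that, with probability at least $1-\varepsilon_0$,
$$
T<\tau,\qquad A_T\cap Q_{(a+1)L}=\emptyset,\qquad \bar\xi_T\text{ is tidy}.
$$
The last two conditions give $\bar\xi_T\equiv2$ on $Q_{(a+1)L}$. A newborn 1 always lies in $A_t$, so the first condition shows that no 1 appears in $Q_L$ up to time $T$. Thus (2.1) holds. ∎

## 5. Proof of Theorem 2

Put
$$
\epsilon=2/\lambda_1,\qquad p=\frac R{1+R},\qquad q=1-p,\qquad q'=q(1+h\epsilon^4/16).
$$
After rescaling time, the birth rates per directed edge are $p$ and $q'$, and the death rates are $p\epsilon$ and $q\epsilon$. Constants may depend on $R$, $h$ and the test function, but not on $\epsilon$. Write $\tilde O(\epsilon^m)$ for $O(\epsilon^m\log^2\epsilon)$.

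We use two facts about the one-type nearest-neighbour contact process with birth rate $1$ per directed edge and small death rate $\epsilon$.

**(F1)** On $\mathbb Z$ or on a half-line, the upper invariant measure dominates the product measure of density $1-4\epsilon$ [10, Sections 2–3]. By self-duality, the process started from a finite set $B$ dies out with probability at most $(4\epsilon)^{|B|}$.

**(F2)** On $\mathbb Z$, the extinction time $\sigma$ from one site satisfies $P(s<\sigma<\infty)\le Ce^{-cs}$; see [6] and [9, Theorem VI.3.23].

The constants in (F2) are uniform in small $\epsilon$. Indeed, the probability is at most twice the probability that the right edge started from $(-\infty,0]$ is negative at some time after $s$. The latter decays exponentially [6] and is monotone in $\epsilon$.

### 5.1 The process seen from the interface

Start with 1's on $(-\infty,0]$ and 2's on $[1,\infty)$. Let $r$ be the rightmost 1 and $\ell$ the leftmost 2. Record $\omega=(\zeta,g,\zeta')$, where
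$$
\zeta=\{j\ge1:\xi(r-j)=0\},\qquad g=\ell-r-1,\qquad\zeta'=\{j\ge1:\xi(\ell+j)=0\}.
$$
Let $k=\max\{j\ge0:[1,j]\subset\zeta\}$ be the length of the gap just behind $r$. Define $k'$ likewise from $\zeta'$.

Births contribute nothing to the drift of $U=q'r+p\ell$. Its drift is therefore
$$
pq\epsilon\big[(1+k')-(1+h\epsilon^4/16)(1+k)\big].\tag{5.1}
$$
We need the time average of $k'-k$ to order $\epsilon^4$.

Call $f(\omega)$ *local* if, for some $n$, it depends only on $\zeta\cap[1,n]$, $g\wedge n$ and $\zeta'\cap[1,n]$. Let $\mathcal I_m$ be the class of bounded functions that, for some $n$, vanish unless
$$
|\zeta\cap[1,n]|+g+|\zeta'\cap[1,n]|\ge m.
$$
Put $\Pi_T(f)=T^{-1}\int_0^Tf(\omega_t)\,dt$.

**Lemma 5.1.** *For $m\ge1$ and $f\in\mathcal I_m$, almost surely $\limsup_T\Pi_T(|f|)=\tilde O(\epsilon^m)$, with a deterministic constant. The same holds with $m=5$ for $k\mathbf 1_{k\ge5}$ and $k'\mathbf 1_{k'\ge5}$. The second moments of $k_t,k'_t,g_t$ are bounded in $t$.*

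*Proof.* For this proof, let the two types share arrows at rate $\min(p,q')$, with extra arrows for the type with the larger birth rate. Let $(\mathcal F_t)$ be the resulting filtration. The occupied set contains the one-type process, started from $\mathbb Z$, that uses the shared arrows and all death marks.

Define an integer marker $X_t\in[r_t,\ell_t)$ that moves by one step only when a birth forces it to. Its jump rate is at most $2$. For $B\subset\mathbb Z$ with $|B|=m$, let $J_B(t)$ indicate that $X_t+B$ is vacant at time $t$.

If $J_B(t)=1$, the one-type dual started from $X_t+B$ at time $t$ dies before reaching time $0$. Let $J_{B,s}(t)$ indicate that it does so with a lifetime in $(s-1,s]$. Then $J_B\le\sum_{s\ge1}J_{B,s}$.

Given $\mathcal F_{(t-s)^+}$, the marker moves more than $10(s+m\log\frac1\epsilon)$ by time $t$ with probability at most $e^{-s}\epsilon^m$. For a fixed starting position, the event concerning the dual is independent of $\mathcal F_{(t-s)^+}$. A union bound over positions, with (F1) and (F2), gives
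$$
E[J_{B,s}(t)\mid\mathcal F_{(t-s)^+}]\le\gamma_{m,s}:=C\big(s+m\log\tfrac1\epsilon\big)\min\{(C\epsilon)^m,me^{-cs}\}.
$$
For small $\epsilon$,
$$
\sum_s\gamma_{m,s}\le(C'\epsilon)^m\log^2\epsilon,\qquad\sum_{m,s}m\sqrt{s\gamma_{m,s}}<\infty.\tag{5.2}
$$

If $f\in\mathcal I_m$, then $|f|$ is bounded by a finite linear combination of $J_B$ with $|B|=m$. Also $\mathbf 1\{\max(k,k',g)\ge m\}\le\sum_BJ_B$, where $B$ ranges over the intervals of length $m$ in $[-2m,2m]$. This proves the moment bounds, and the other bounds in expectation.

For the almost sure bounds, centre $J_{B,s}(t)$ by its conditional expectation. The centred variables at times more than $s$ apart are orthogonal. So their integral over $[0,T]$ has $L^2$ norm at most $\sqrt{2sT\gamma_{m,s}}$.

By (5.2), the centred part of each sum above has $L^2$ norm $O(\sqrt T)$. By Borel–Cantelli it is almost surely $o(T)$ along $T=n^2$. Monotonicity of the uncentred integrals handles the remaining $T$. ∎

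Let $\mathcal B_i$ and $\mathcal D_i$ be the generators of unit-rate births and deaths of type $i$, acting on $\omega$. Put
$$
\mathcal G_i=\mathcal B_i+\epsilon\mathcal D_i,\qquad\mathcal B=p\mathcal B_1+q\mathcal B_2,\qquad\mathcal D=p\mathcal D_1+q\mathcal D_2,\qquad\mathcal G=\mathcal B+\epsilon\mathcal D.
$$
If $f$ is local, then $\mathcal B_if$ is local and lies in $\mathcal I_1$. Also, $\mathcal D_if$ is bounded and agrees with a local function on $\{k,k'\le4\}$. So it is a local function plus an element of $\mathcal I_5$.

The true generator is $\mathcal G+(q'-q)\mathcal B_2$. The martingale law of large numbers and Lemma 5.1 show that, for local $f$, almost surely for all large $T$,
$$
\Pi_T(\mathcal Gf)=\tilde O(\epsilon^5).\tag{5.3}
$$
Only finitely many test functions are used below, and they do not depend on $\epsilon$. We write $\Pi=\Pi_T$, with $T$ large enough for all of them.

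### 5.2 The contact process on a half-line

Let $\nu$ be the upper invariant measure of the one-type process on $\{1,2,\dots\}$, with birth rate $1$ per directed edge and death rate $\epsilon$. Encode a configuration by $(\zeta,g)$, where $g+1$ is the first occupied site and $\zeta=\{j\ge1:g+1+j\text{ is vacant}\}$. Stationarity says that $\nu(\mathcal G_1f)=0$ for local $f(\zeta,g)$.

Let $\mathsf a$ be the law of $\zeta$ given $g=0$, and let $\mathsf b$ be the law of $g$. Put
$$
\Delta=\nu-\mathsf a\otimes\mathsf b,\qquad\pi=\mathsf a\otimes\mathsf b\otimes\mathsf a.
$$
By (F1), both $\nu$ and $\pi$ give $O(\epsilon^m)$ to functions in $\mathcal I_m$, and $O(\epsilon^5)$ to $k\mathbf 1_{k\ge5}$.

**Lemma 5.2.** *For local $f(\zeta,g)$ we have $\Delta(f)=O(\epsilon^4)$. For $i,j\ge1$,*
$$
\Delta(k=i,g=j)=\Delta_{ij}\epsilon^4+O(\epsilon^5),
$$
*where $\Delta_{11}=-\frac1{24}$, $\Delta_{12}=-\frac1{16}$, $\Delta_{21}=\frac1{16}$, and all other $\Delta_{ij}$ are zero.*

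*Proof.* Let $\phi(A)=\nu(A\text{ is vacant})$. Let $e(A)$ be the number of edges $(x,y)$ of the half-line with $x\in A$ and $y\notin A$. Summing over these edges in the last term, stationarity gives
$$
(e(A)+\epsilon|A|)\phi(A)=\epsilon\sum_{x\in A}\phi(A\setminus x)+\sum_{(x,y)}\phi(A\cup y).\tag{5.4}
$$
By (F1), $\epsilon^{-|A|}\phi(A)$ is bounded for each $A$. Induction on the order, and then on $|A|$, gives an asymptotic expansion $\phi(A)\sim\epsilon^{|A|}\sum_n\phi_n(A)\epsilon^n$ with
$$
e(A)\phi_n(A)=\sum_{x\in A}\phi_n(A\setminus x)-|A|\phi_{n-1}(A)+\sum_{(x,y)}\phi_{n-1}(A\cup y).\tag{5.5}
$$
Here $\phi_{-1}=0$ and $\phi_n(\emptyset)=\mathbf 1_{n=0}$.

Since $e$ is additive over maximal intervals, induction shows that $\phi_0$ is multiplicative over them. Its values on $[1,n]$ for $n=1,2,3,4$ are $1,\frac32,\frac52,\frac{35}8$. Its values on intervals of length $1,2,3$ not containing $1$ are $\frac12,\frac12,\frac58$.

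The further coefficients we need are below. We abbreviate $\{1,2,4\}$ to $124$, and so on.

| Coefficient | $e(A)$ | Right side of (5.5) | Value |
|---|---|---|---|
| $\phi_1(1)$ | 1 | $-1+\frac32$ | $1/2$ |
| $\phi_1(2)$ | 2 | $-\frac12+(\frac32+\frac12)$ | $3/4$ |
| $\phi_1(j),\ j\ge3$ | 2 | $-\frac12+(\frac12+\frac12)$ | $1/4$ |
| $\phi_1(12)$ | 1 | $(\frac12+\frac34)-3+\frac52$ | $3/4$ |
| $\phi_1(13)$ | 3 | $(\frac12+\frac14)-1+(\frac52+\frac52+\frac12)$ | $7/4$ |
| $\phi_1(1j),\ j\ge4$ | 3 | $(\frac12+\frac14)-1+(\frac34+\frac12+\frac12)$ | $1/2$ |
| $\phi_1(23)$ | 2 | $(\frac34+\frac14)-1+(\frac52+\frac58)$ | $25/16$ |
| $\phi_1(24)$ | 4 | $(\frac34+\frac14)-\frac12+(\frac34+\frac58+\frac58+\frac14)$ | $11/16$ |
| $\phi_1(34)$ | 2 | $(\frac14+\frac14)-1+(\frac58+\frac58)$ | $3/8$ |
| $\phi_1(123)$ | 1 | $(\frac34+\frac74+\frac{25}{16})-\frac{15}2+\frac{35}8$ | $15/16$ |
| $\phi_1(124)$ | 3 | $(\frac34+\frac12+\frac{11}{16})-\frac94+(\frac{35}8+\frac{35}8+\frac34)$ | $49/16$ |
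| $\phi_1(134)$ | 3 | $(\frac74+\frac12+\frac38)-\frac32+(\frac{35}8+\frac{35}8+\frac58)$ | $7/2$ |
| $\phi_2(1)$ | 1 | $-\frac12+\frac34$ | $1/4$ |
| $\phi_2(2)$ | 2 | $-\frac34+(\frac34+\frac{25}{16})$ | $25/32$ |
| $\phi_2(3)$ | 2 | $-\frac14+(\frac{25}{16}+\frac38)$ | $27/32$ |
| $\phi_2(13)$ | 3 | $(\frac14+\frac{27}{32})-\frac72+(\frac{15}{16}+\frac{15}{16}+\frac72)$ | $95/96$ |

Modulo $\mathcal I_4$, local functions are spanned by the indicators of $\{g=j,A\subset\zeta\}$. We have
$$
\nu(g=j,A\subset\zeta)=\phi\big([1,j]\cup(A+j+1)\big)-\phi\big([1,j+1]\cup(A+j+1)\big).
$$
The measure $\Delta$ vanishes on this event if $j=0$ or $A=\emptyset$. In all cases, multiplicativity of $\phi_0$ cancels the leading term:
$$
\Delta(g=j,A\subset\zeta)=O(\epsilon^{j+|A|+1}).\tag{5.6}
$$
For the first assertion, only the case $j=|A|=1$ remains.

Equation (5.4) for $\{1\}$ gives $\nu(g=1)=\epsilon\,\nu(g=0)$. Hence
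$$
\Delta(g=1,i\in\zeta)=\phi(\{1,i+2\})-\phi(\{1,2,i+2\})-\epsilon\big[\phi(\{i+1\})-\phi(\{1,i+1\})\big].
$$
The coefficient of $\epsilon^3$ is $\frac74-\frac52-\frac34+\frac32=0$ if $i=1$. It is $\frac12-\frac34-\frac14+\frac12=0$ if $i\ge2$. This proves the first assertion.

Up to $O(\epsilon^5)$, the table gives
$$
\begin{aligned}
\Delta(g=1,k\ge1)&=\phi(13)-\phi(123)-\epsilon[\phi(2)-\phi(12)]\\
&=\big(\tfrac{95}{96}-\tfrac{15}{16}-\tfrac{25}{32}+\tfrac34\big)\epsilon^4=\tfrac1{48}\epsilon^4,\\[4pt]
\Delta(g=1,k\ge2)&=\phi(134)-\phi(1234)-\epsilon[\phi(23)-\phi(123)]\\
&=\big(\tfrac72-\tfrac{35}8-\tfrac{25}{16}+\tfrac52\big)\epsilon^4=\tfrac1{16}\epsilon^4,\\[4pt]
\Delta(g=2,k\ge1)&=\phi(124)-\phi(1234)-[\phi(12)-\phi(123)]\frac{\phi(2)-\phi(12)}{1-\phi(1)}\\
&=\tfrac34\epsilon^3-\tfrac{21}{16}\epsilon^4-\big(\tfrac32\epsilon^2-\tfrac74\epsilon^3\big)\big(\tfrac12\epsilon-\tfrac14\epsilon^2\big)=-\tfrac1{16}\epsilon^4.
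\end{aligned}
$$
Together with (5.6), these determine all the $\Delta_{ij}$. ∎

### 5.3 The mean gap behind each edge

Put $\mu=\Pi-\pi$.

**Lemma 5.3.** *For local $u$, we have $\mu(\mathcal Bu)=-\pi(\mathcal Gu)+\tilde O(\epsilon^5)$.*

*Proof.* The generator $\mathcal G_1$ leaves $\zeta'$ fixed. Stationarity of $\nu$ and Lemma 5.2 therefore give
$$
\pi(\mathcal G_1u)=-\int\Delta\big(\mathcal G_1u(\cdot,\cdot,\zeta')\big)\,\mathsf a(d\zeta')=O(\epsilon^4).\tag{5.7}
$$
The reflected identity holds for $\mathcal G_2$. With (5.3), this gives $\mu(\mathcal Gu)=\tilde O(\epsilon^4)$.

Local functions are spanned by the monomials $\mathbf 1\{A\subset\zeta,\ g\ge j,\ A'\subset\zeta'\}$, of degree $|A|+j+|A'|$. Let $f$ be a monomial of degree $m\ge1$. Every birth removes one vacancy. So on configurations with at most $m$ vacancies in total, $\mathcal Bf=-c_ff$ for a constant $c_f>0$. It follows that $\mathcal Bf+c_ff$ is a combination of monomials of degree greater than $m$.

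By downward induction on the degree, every local $f$ can be written as
$$
f=\text{constant}+\mathcal Bv+f_5,\qquad v\text{ local},\quad f_5\in\mathcal I_5 .
$$
Consequently $\mu(f)=-\epsilon\mu(\mathcal Dv)+\tilde O(\epsilon^4)$. Since $\mathcal Dv$ is local modulo $\mathcal I_5$, four iterations give $\mu(f)=\tilde O(\epsilon^4)$ for every local $f$.

Now use $\mu(\mathcal Bu)=\mu(\mathcal Gu)-\epsilon\mu(\mathcal Du)$ and (5.3). ∎

For a function $u(k,g)$ with $u(0,\cdot)=0$, and for $k\ge1$,
$$
\mathcal Bu=p\,[u(k-1,g)-2u(k,g)]+\mathbf 1_{g\ge1}[q\,u(k,g-1)-u(k,g)].
$$
Indeed, a birth from $r$ in either direction resets $k$ to $0$. A birth into the gap behind $r$ from its far end lowers $k$ by one. A birth from $\ell$ to the left lowers $g$ by one.

Define $u$ recursively by $\mathcal Bu=-k$ on $\{k+g\le4\}$, and put $u=0$ elsewhere. Then $u$ is local. It vanishes when $k=0$, and $\mathsf a(k\ge1)=O(\epsilon)$. So the reflected form of (5.7) gives $\pi(\mathcal G_2u)=O(\epsilon^5)$.

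By Lemmas 5.1–5.3, up to errors $\tilde O(\epsilon^5)$,
$$
\mu(k)=-\mu(\mathcal Bu)=p\,\pi(\mathcal G_1u)=-p\,\Delta(\mathcal B_1u)=\Delta(k)+q\,\Delta(\mathcal B_2u).
$$
That is,
$$
\Pi(k)=\nu(k)+q\,\Delta(\mathcal B_2u)+\tilde O(\epsilon^5).\tag{5.8}
$$

The function $\mathcal B_2u$ vanishes if $k=0$ or $g=0$. Otherwise it equals $d_{kg}:=u(k,g-1)-u(k,g)$. The recursion gives
$$
u(1,0)=\frac1{2p},\qquad u(2,0)=\frac5{4p},
$$
$$
(1+2p)d_{11}=\tfrac12,\qquad(1+2p)d_{12}=q\,d_{11},\qquad(1+2p)d_{21}=\tfrac54+p\,d_{11}.
$$
With $\chi=q/(1+2p)=1/(3R+1)$, these become
$$
q\,d_{11}=\frac\chi2,\qquad q\,d_{12}=\frac{\chi^2}2,\qquad q\,d_{21}=\frac{17\chi-2\chi^2}{12}.
$$
By Lemma 5.2, the coefficient of $\epsilon^4$ in $q\,\Delta(\mathcal B_2u)$ is
$$
-\frac\chi{48}-\frac{\chi^2}{32}+\frac{17\chi-2\chi^2}{192}=\frac{13\chi-8\chi^2}{192}=\frac{F(\chi)}{16}.
$$

The same calculation applies to $k'$, with $p$ and $q$ exchanged. This replaces $\chi$ by $R/(R+3)$. Subtracting the two versions of (5.8) gives
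$$
\Pi(k'-k)=\frac{\kappa(R)}{16}\epsilon^4+\tilde O(\epsilon^5).\tag{5.9}
$$

### 5.4 Conclusion

By the moment bounds in Lemma 5.1, the martingale part of $U_t$ has second moment $O(t)$. It is therefore almost surely $o(t)$. Combining (5.1), (5.9) and $\Pi(k)=\tilde O(\epsilon)$, almost surely for all large $t$,
$$
\frac{U_t}t=\frac{pq}{16}\big(\kappa(R)-h\big)\epsilon^5+\tilde O(\epsilon^6).
$$

Suppose $h<\kappa(R)$, and fix $\epsilon$ small. Along the integers, $g_n/n\to0$ by Borel–Cantelli. Also, $r$ increases only by unit steps, at rate at most one. Hence there is a deterministic $v>0$ with $\liminf_t r_t/t\ge2v$ almost surely.

Return to the graphical construction of Section 2. Let $\xi^+,\xi^-,\xi^\circ,\xi^{\mathbb Z}$ start with 1's on $(-\infty,n]$, $[-n,\infty)$, $[-n,n]$, $\mathbb Z$ respectively, and with 2's elsewhere. Let $E$ be the event that, for all $t\ge0$, the rightmost 1 of $\xi^+_t$ lies to the right of $vt$ and the leftmost 1 of $\xi^-_t$ lies to the left of $-vt$. For large $n$ we have $P(E)>0$.

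While $\xi^\circ$ contains a 1, let $l^\circ$ and $r^\circ$ be its extreme 1's. The usual nearest-neighbour coupling gives
$$
\xi^\circ=\xi^+\text{ on }[l^\circ,\infty),\qquad\xi^\circ=\xi^-\text{ on }(-\infty,r^\circ],\qquad\xi^\circ=\xi^{\mathbb Z}\text{ on }[l^\circ,r^\circ].
$$
Every transition preserves these identities. An arrow into an occupied endpoint has no effect. When an endpoint advances, monotonicity puts a 1 at the new site in the three larger processes.

On $E$, the identities force $l^\circ_t<-vt$ and $r^\circ_t>vt$. So the 1's of $\xi^\circ$ never reduce to a single particle, and never die out. By monotonicity, on $E$ every process that starts with 1's on $[-n,n]$ agrees with $\xi^{\mathbb Z}_t$ on $[-vt,vt]$ for all $t$.

Now start from any configuration with infinitely many 1's, and apply Lemma 2.1 to the translates of $E$ at time $1$. Almost surely, for all large $t$, the process agrees on $[-vt/2,vt/2]$ with the process started from all 1's at time $1$. That process contains no 2's and has density at least $1-4\epsilon$ by (F1). So type 1 wins.

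If $h>\kappa(R)$, then $\limsup_t\ell_t/t$ is at most a negative constant. The same argument, with the types exchanged, shows that type 2 wins. ∎
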